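\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathrsfs,hyperref}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\title[Ancient cylindrical flows]{A short proof of the classification of ancient cylindrical mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bamler and Lai proved that an ancient, asymptotically cylindrical mean curvature flow is, up to a Euclidean factor, a round cylinder, an ancient oval, a bowl soliton or a flying wing. We give a short proof of this theorem in all dimensions and with no convexity assumption.

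The main tool is a weighted comparison principle between an arbitrary weak flow and an arrival time function with bounded Hessian. Together with a degree argument, it shows that every asymptotically cylindrical flow is a limit of compact, uniformly non-collapsed flows. The same two tools then give its symmetries and identify it with one of the known examples. The proof needs no asymptotic expansion and no analysis of tip regions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A tangent flow describes a singularity as seen from one point. To understand a whole neighborhood of the singularity, one has to let the center of rescaling move, and the resulting limits are ancient solutions that need not be self-similar. Near a cylindrical singularity of mean curvature flow, the non-flat limits look like cylinders in the distant past. Ilmanen's \emph{Mean Convex Neighborhood Conjecture} therefore reduces to a question about such flows.

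Their classification began with work of Angenent--Daskalopoulos--\v{S}e\v{s}um \cite{ADS} and Brendle--Choi \cite{BC} on non-collapsed flows. Choi, Haslhofer, Hershkovits and White \cite{CHH,CHHW} treated cylinders with one Euclidean direction without assuming convexity. For non-collapsed flows with more Euclidean directions see \cite{CHHtr,CH4,CDZ} and the references there. The general case was settled by Bamler and Lai in two papers. The first \cite{BL1} expands the flow to arbitrary order as $t\to-\infty$ and characterizes the bowl. The second \cite{BL2} controls the difference of two flows by a leading mode condition, proved by induction over thresholds. Choi and Haslhofer \cite{CH} have since found a shorter argument when the convergence to the cylinder is fast or slow. It starts from the asymptotics of Du and Zhu and does not treat mixed convergence, which is the case of the flying wings.

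The proof given here does not distinguish between these rates of convergence. We first show that the flow is a limit of mean convex flows, so that convexity is known before the classification starts. Besides standard parabolic theory and basic facts about Brakke flows and convex flows, we use the regularity theory of compact mean convex flows, in the form stated in Theorem~\ref{Thm_mc}. We use no earlier classification or asymptotic result for ancient cylindrical flows.

\subsection{Statement of the main results}
Fix $0\le k<n$, put $m=n-k$, and write $p=(x,y)\in\IR^k\times\IR^{m+1}$. The round shrinking $(n,k)$-cylinder has time-slices $\{u_0=t\}$, where
\[ u_0(p):=-\frac{|y|^2}{2m}. \]

\begin{Definition}\label{Def_ac}
An $n$-dimensional, unit-regular, integral Brakke flow $\MM=(\mu_t)_{t<T}$ in $\IR^{n+1}$, $T\le\infty$, is \textbf{asymptotically $(n,k)$-cylindrical} if its parabolic rescalings $\la^{-1}\MM$ converge to this cylinder as $\la\to\infty$, locally smoothly on $\{t<0\}$ and with multiplicity one.
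\end{Definition}

\begin{Theorem}[Bamler--Lai]\label{Thm_main}
An asymptotically $(n,k)$-cylindrical flow is smooth until it becomes extinct, non-collapsed, convex, and rotationally symmetric about an axis parallel to $\IR^k$. It is one of the following:
\begin{enumerate}[label=(\Alph*)]
\item a round shrinking cylinder;
\item one of the ancient ovals of \cite{W03,HH,DH}, possibly times a Euclidean factor;
\item the $(m+1)$-dimensional bowl soliton times $\IR^{k-1}$;
\item one of the flying wings of \cite{HIMW}, possibly times a Euclidean factor; in this case $k\ge2$.
\end{enumerate}
\end{Theorem}

Let us recall how these examples are constructed. For $\beta\ge0$ consider the problem
\begin{equation}\label{eq_Dir}
\Delta f-\frac{D^2f(Df,Df)}{\beta^2+|Df|^2}=-1\ \text{ in }\EE,\qquad f=0\ \text{ on }\partial\EE,
\end{equation}
on an ellipsoid $\EE=\{\sum_{i=1}^l a_ix_i^2+|y|^2\le R^2\}\subset\IR^l\times\IR^{m+1}$. If $\beta=0$, the level sets of $f$ form the mean curvature flow of $\partial\EE$. If $\beta>0$, the graph of $-f/\beta$ is a translator of speed $1/\beta$. The ovals ($\beta=0$) and the flying wings ($\beta>0$) are obtained as limits of $f-f(0)$ along large, elongated ellipsoids. We prove the following more precise statement.

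\begin{Theorem}\label{Thm_precise}
Let $\MM$ be asymptotically $(n,k)$-cylindrical. After a translation in space and time and a rotation of $\IR^k$, we have $\mu_t=\mathcal H^n\lfloor\{u=t\}$ for all $t<T$, where $u:\IR^{n+1}\to\IR$ has the form
\[ u=b\cdot x''+f(x',y),\qquad x=(x',x'')\in\IR^l\times\IR^{k-l},\quad b\in\IR^{k-l}, \]
for some $0\le l\le k$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item The sets $\{u\ge t\}$ are convex. For $t<\sup u$ they are smooth and uniformly non-collapsed, and the curvature of the flow is bounded on $\{u\le t\}$.
\item The function $f$ has compact superlevel sets, is even in each of $x_1,\dots,x_l$ and radial in $y$, and $\max f=f(0)=0$.
\item It is a locally uniform limit of functions $f_j-f_j(0)$, where $f_j$ solves \eqref{eq_Dir} with $\beta=|b|$ on ellipsoids with $R\to\infty$ and $0<a_i\to0$.
\end{enumerate}
\end{Theorem}

The Mean Convex Neighborhood Conjecture follows by a known blow-up argument, which we include for completeness.

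\begin{Corollary}[Bamler--Lai]\label{Cor_MCN}
Suppose that a unit-regular, integral Brakke flow, defined on an open time interval, has a multiplicity one $(n,k)$-cylinder as a tangent flow at $(p_0,t_0)$. Then near this point its support is the graph $\{t=u(p)\}$ of a continuous function on a neighborhood of $p_0$. The mean curvature is non-zero at nearby regular points, and the tangent flows at nearby singular points are multiplicity one $(n,k')$-cylinders with $k'\le k$.
\end{Corollary}

Bamler and Lai also parameterize the space of these ancient flows by asymptotic invariants. We do not discuss that further result.

\subsection{Structure of the paper and overview of the proof}
We measure the distance from a weak flow $X$ to a flow with arrival time $u$ by the function $u(p)-t$ on $X$. This makes sense everywhere, whether or not one flow is a graph over the other. In Section~\ref{sec_comp} we show that a bound $|u-t|\le a(1+|p|^2)^2$ persists for a unit time, up to a factor that depends only on a bound for $D^2u$. This estimate is the main new ingredient.

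Consequently, the part of $X$ far from the cylindrical region hardly affects the distance at smaller scales. In Section~\ref{sec_decay} we deduce that the distance between two nearly cylindrical flows decays from large scales to small scales, provided finitely many moments agree at the smallest scale.

In Section~\ref{sec_shoot} we match these moments by a degree argument. Section~\ref{sec_I} applies it twice. The first application is to perturbations of a long capped cylinder. Since \emph{every} small perturbation is non-collapsed, we need no information about the sign or size of the modes of $\MM$, and we conclude that $\MM$ is non-collapsed and convex. A Liouville theorem then gives the linear part of $u$, and equality of moments gives the symmetries. The second application is to the solutions of \eqref{eq_Dir}. Section~\ref{sec_II} proves Corollary~\ref{Cor_MCN}.

Several of the ideas have precedents. The barrier in Section~\ref{sec_comp} is a sup-convolution over balls of variable radius, a device of Caffarelli \cite{Caf}. The estimate takes the place of the Harnack-type inequality of \cite{BL2}. It is related to the non-concentration estimates of Sun--Wang--Xue \cite{SWX} and to Sz\'ekelyhidi's use of time translates as barriers (see \cite[Section~2]{DHS}). Section~\ref{sec_decay} is a three-annulus argument in the manner of Simon \cite{Sim}. Uniqueness from finitely many modes at one time goes back to \cite{ADS}, and comparison with a best-fitting model to \cite{CHHtr,BL1,BL2}. Topological shooting near a cylinder was used by Angenent--Vel\'azquez \cite{AV} to construct degenerate neckpinches.

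\section{Preliminaries}

Constants $C,c>0$ may change from line to line, and dependence on $n$ is suppressed. We write $\jp p=(1+|p|^2)^{1/2}$, and $D$ denotes spatial derivatives. For a function $U$, a set $X\subset\IR^{n+1}\times\IR$ and $\rho>0$ we put
\[ U^\rho(p)=\rho^{-2}U(\rho p),\qquad X^\rho=\{(p/\rho,t/\rho^2):(p,t)\in X\}. \]

\subsection{Weak flows and arrival times}
A closed set $X\subset\IR^{n+1}\times\IR$ is a \textbf{weak flow at} $(p_1,t_1)\in X$ if the following holds. Whenever a smooth function $\varphi$, restricted to $X\cap\{t\le t_1\}$, has a local maximum at $(p_1,t_1)$, there is a hyperplane $S\subset\IR^{n+1}$ such that at this point
\begin{equation}\label{eq_W}
S\perp D\varphi\qquad\text{and}\qquad\partial_t\varphi\ge\tr_SD^2\varphi .
\end{equation}
This is the viscosity form of the avoidance principle \cite{ES,CGG,Ilm}. It holds for smooth flows and level set flows, and it passes to closed unions and Hausdorff limits. It also holds for the support of a Brakke flow. Indeed, if it failed at a strict maximum with value $0$, then Brakke's inequality for the test function $(\varphi+\beta)_+^3$, with $\beta>0$ small, would show that the point is not in the support.

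A continuous function $U$ on an open set is an \textbf{arrival time} if its graph $\{t=U(p)\}$ is a weak flow at each of its points. If $U\in C^{1,1}$ and $DU\neq0$, then the level sets are locally graphical mean curvature flows. So $U$ is smooth and
\begin{equation}\label{eq_AT}
\tr_{DU^\perp}D^2U=-1,\qquad H=1/|DU| .
\end{equation}

\begin{Lemma}\label{Lem_smooth}
If smooth arrival times $U_j$ without critical points converge locally uniformly to $u_0$ on an open subset of $\{y\ne0\}$, then they converge locally smoothly.
\end{Lemma}

\begin{proof}
This is White's one-sided minimization argument. The unit vector field $-DU_j/|DU_j|$ has positive divergence. Apply the divergence theorem to the part of $\{U_j<t\}\cap\{u_0>t-\beta\}$ in a ball, and let $j\to\infty$ and then $\beta\to0$. We find that the area of $\{U_j=t\}$ in the ball is at most that of $\{u_0=t\}$ plus $o(1)$. So the Gaussian density ratios at a small fixed scale are close to $1$. By the local regularity theorem \cite{W05}, the flows converge smoothly with multiplicity one. The limit has non-zero speed, so the arrival times converge smoothly too.
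\end{proof}

\subsection{Mean convex flows}
A mean convex domain is \textbf{$\alpha$-non-collapsed} if each boundary point is touched from inside and from outside by balls of radius $\alpha/H$. We use the following results of Haslhofer--Kleiner \cite[Theorems 1.5, 1.8, 1.14]{HK}, which build on work of White and Andrews, and of Colding--Minicozzi \cite{CM16}.

\begin{Theorem}\label{Thm_mc}
Let $K_t$ be the level set flow of a compact, smooth, $\alpha$-non-collapsed domain.
\begin{enumerate}[label=(\alph*)]
\item The flow stays $\alpha$-non-collapsed. If $H\le r^{-1}$ at a regular point and the flow has existed for time $r^2$, then the second fundamental form satisfies $|\nabla^i\mathrm{II}|\le C(\alpha,i)r^{-i-1}$ at that point.
\item The arrival time is twice differentiable everywhere and smooth away from its critical set. At a critical point its Hessian is that of the arrival time of a round sphere or cylinder.
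\item Consider an ancient Hausdorff limit of such flows, with $\alpha$ fixed, which is not a static halfspace. Its time-slices are convex, and until the extinction time it is smooth and $\alpha$-non-collapsed with $H>0$. The final slice, if there is one, has dimension at most $n-1$.
\end{enumerate}
\end{Theorem}

\begin{Definition}
Let $\La\ge1$. A function $u\in C^1(\IR^{n+1})$ is a \textbf{$\La$-model} if $Du$ is $\La$-Lipschitz and $u$ is an arrival time on $\{u>-3\}$. It is \textbf{entire} if it is an arrival time on $\IR^{n+1}$.
\end{Definition}

If $u$ is a $\La$-model, then so is $u^\rho$ for $\rho\le1$, and for all $\rho$ if $u$ is entire. Fix a smooth non-decreasing function $h:\IR\to[-4,\infty)$ that is constant on $(-\infty,-4]$ and the identity on $[-3,\infty)$.

\begin{Lemma}\label{Lem_model}
Let $K\subset\{u_0\ge-6\}$ be a compact, smooth, $\alpha$-non-collapsed domain, and let $U$ be the arrival time of its level set flow, started at time $-5$. Then $h\circ U$, extended by a constant, is a $\La(\alpha)$-model with values in $[-4,1]$.
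\end{Lemma}

\begin{proof}
Comparison with a cylinder gives $U\le1$. Interior balls have bounded radius, so $|DU|=1/H\le C(\alpha)$. At a regular point the entries of $D^2U$ are, up to sign, $\mathrm{II}/H$, $\nabla H/H^2$ and $(\Delta H+|\mathrm{II}|^2H)/H^3$. So Theorem~\ref{Thm_mc}(a), with $r=\min\{1,1/H\}$, and Theorem~\ref{Thm_mc}(b) give $|D^2U|\le C(\alpha)$ on $\{U\ge-4\}$.
\end{proof}

\subsection{The Dirichlet problem}\label{subsec_Dir}
We allow $a_i=0$ in \eqref{eq_Dir}, and then require $f$ to be independent of $x_i$. There is a unique solution $f_\EE\ge0$. For $\beta>0$ it is smooth \cite[Section~7]{ES}, \cite[Sections 8--9]{HIMW}. For $\beta=0$ it is the arrival time of a convex flow, so it is smooth and has no critical points on $\{y\ne0\}$ \cite{Hui}. By the maximum principle, $f_\EE$ has the symmetries of $\EE$, is non-increasing in $|y|$, increases with $\EE$, and is at most $\frac1{2m}(R^2-\sum a_ix_i^2-|y|^2)$.

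It also depends continuously on $(a_1,\dots,a_l,R)$, locally uniformly. By monotonicity and the last bound, the only point to check is that an unbounded $\EE$ is correctly approximated from inside. Take the supremum of the solutions on all bounded ellipsoids in the interior of $\EE$. It is an increasing limit of solutions, hence a viscosity supersolution, and it is invariant under the translations that preserve $\EE$. By comparison on the bounded cross-section, it is at least $f_\EE$.

\section{A weighted comparison principle}\label{sec_comp}

\subsection{Overview and main result}

\begin{Proposition}\label{Prop_comp}
For every $\La$ there is a $C_0\ge1$ with the following property. Let $u$ be a $\La$-model, let $X$ be a weak flow for $t>-1$, and let $\sigma=\pm1$ and $a\ge0$. If
\[ \sigma(u(p)-t)\le a\jp p^4\quad\text{on }X\cap\{t=-1\}, \]
then
\[ \sigma(u(p)-t)\le C_0a\jp p^4\quad\text{on }X\cap\{|t|\le1\}. \]
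\end{Proposition}

If one compares $u-t$ directly with a barrier $\psi$, then at a contact point the two tangent planes make an angle of order $|D\psi|/|Du|$. This produces an error of the same size, which is uncontrolled where the curvature $1/|Du|$ is large. However, the parallel hypersurfaces at distance $\delta$ from a mean curvature flow are strict barriers, and in \eqref{eq_AT} they gain a term of order $\delta/|Du|$. So we evaluate $u$ at a point displaced by $\delta$, where $\delta$ is much larger than $|D\psi|$ in the region of high curvature.

\subsection{Proof of Proposition~\ref{Prop_comp}}
We may assume that $a>0$. We will choose $\eps_0$ small, then $R$ large, then $M$ large, depending only on $\La$. The constants $C,c$ do not depend on these three. Put
\[ \psi=2ae^{M(t+1)}(R^2+|p|^2)^2,\qquad\text{so that}\qquad\partial_t\psi=M\psi,\quad|D\psi|+|D^2\psi|\le C\psi/R. \]
Let $Y$ be a mollification of $Du$ at unit scale. Then $|Y-Du|+|DY|+|D^2Y|\le C$. Define
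\[ \delta(p,t)=\frac{\eps_0}{\jp{Y(p)}}\cdot\frac{\psi}{1+\psi}. \]
If $|q-p|\le1$ and $r=|Du(q)|$, then $1+r$ is comparable to $\jp{Y(p)}$. Hence
\begin{equation}\label{eq_delta}
c\eps_0\le\frac{(1+r)\delta}{\min\{\psi,1\}}\le C\eps_0,\qquad|D\delta|+|D^2\delta|\le C\delta,\qquad0\le\partial_t\delta\le M\delta .
\end{equation}
For $(p,t)\in X$ with $|t|\le1$, and for $|q-p|\le\delta(p,t)$, let
\[ Z(p,t,q)=\sigma(u(q)-t)+\frac{\delta^2-|q-p|^2}{4n}-\psi . \]
It suffices to show that $Z<0$, because we can then take $q=p$.

By \eqref{eq_delta} we can fix $\eps_0<1$ so small that
\begin{equation}\label{eq_eps0}
Z\le\sigma(u(p)-t)-\tfrac34\psi,\qquad(1+r)\,\partial_t\delta\le\tfrac12M\psi .
\end{equation}
Thus $Z<0$ at $t=-1$. Since $u$ grows at most quadratically, $Z\to-\infty$ as $|p|\to\infty$, and $Z<0$ everywhere if $a$ is large. Increasing $a$ preserves the hypothesis. So if the claim fails, we may assume that $\max Z=0$. Let the maximum be attained at $(p,t,q)$, where $t>-1$. Write $q=p+\delta\xi$ with $|\xi|\le1$, and put $r=|Du(q)|$.

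\medskip
\emph{Case 1: $\psi\ge1$.} For $(p',t')$ near $(p,t)$ take $q'=p'+\delta(p',t')\xi$. In $Z(p',t',q')$ replace $\sigma u(q')$ by its lower bound
\[ \sigma u(q)+\sigma Du(q)\cdot(q'-q)-\tfrac\La2|q'-q|^2. \]
This gives a smooth function $\varphi(p',t')$ to which \eqref{eq_W} applies. By \eqref{eq_delta} and \eqref{eq_eps0}, we have $\partial_t\varphi\le1-\frac12M\psi$ and $|D^2\varphi|\le C\psi$. This is a contradiction for large $M$.

\medskip
From now on $\psi<1$. Then $Z=0$ implies $|u(q)-t|<1$, so $u$ is an arrival time near $q$.

\medskip
\emph{Case 2: $\psi<1$ and $|\xi|<1$.} If $\sigma=-1$, then the function $-t'-|q'-p|^2/4n$ of $(q',t')$ has a local maximum on the graph of $u$. So \eqref{eq_W} gives $-1\ge-\frac12$, which is false. If $\sigma=1$, then keep $q$ fixed and take $\varphi=Z(\cdot,\cdot,q)$. We have $\partial_t\varphi\le-1-\frac12M\psi$ and $\tr_SD^2\varphi\ge-\frac12-C\psi$ for every $S$. This contradicts \eqref{eq_W} for large $M$.

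\medskip
\emph{Case 3: $\psi<1$ and $|\xi|=1$.} Since $q$ maximizes $Z(p,t,\cdot)$ on a ball, $\sigma Du(q)-\frac\delta{2n}\xi$ is a non-negative multiple of $\xi$. Thus
\[ \sigma Du(q)=r\xi,\qquad s:=\frac{\delta}{2nr}\in(0,1], \]
and $u$ is smooth near $q$. Let $Q$ be the orthogonal projection onto $\xi^\perp$, and let $\hat\xi(p')$ be the unit vector in the direction of $\xi-\frac{\sigma}{2nr}Q(p'-p)$. At $p$ we have $D\hat\xi=-\frac\sigma{2nr}Q$ and $\xi\cdot D^2\hat\xi=-(2nr)^{-2}Q$. We apply \eqref{eq_W} to
\[ \varphi(p',t')=\sigma\Big(u\big(p'+\delta(p',t')\hat\xi(p')\big)-t'\Big)-\psi(p',t'). \]
With $J=I-\sigma sQ+\xi\otimes D\delta$, its derivatives at $(p,t)$ are
\begin{align*}
\partial_t\varphi&=-\sigma+r\,\partial_t\delta-M\psi\le-\sigma-\tfrac12M\psi,\\
D\varphi&=r\xi+rD\delta-D\psi,\\
D^2\varphi&=\sigma J^TD^2u(q)J-\tfrac s{2n}Q+rD^2\delta-D^2\psi .
\end{align*}
In particular $|D^2\varphi|\le C$. Since $\tr_{\xi^\perp}D^2u(q)=-1$ and $s\le1$, we get
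\[ \tr_{\xi^\perp}D^2\varphi\ge-\sigma(1-\sigma s)^2-\tfrac12s-C\psi\ge-\sigma+\tfrac12s-C\psi . \]
Since $S\perp D\varphi$, the sine of the angle between $S$ and $\xi^\perp$ is at most $|D\delta|+|D\psi|/r$. Therefore \eqref{eq_W} implies
\[ \tfrac12M\psi+\tfrac12s\le C\psi+\frac{C\psi}{Rr}. \]
On the other hand, \eqref{eq_delta} gives
\[ s\ge\frac{c\eps_0\psi}{r(1+r)}\ge c\eps_0\psi\Big(\frac1r-1\Big). \]
These two inequalities are incompatible if $R$ and $M$ are large. \qed

\section{Decay of the distance between two flows}\label{sec_decay}

\subsection{Terminology and statement of the main results}
For $0<\eps<\frac14$ let
\[ G_\eps=\{|x|\le\eps^{-1},\ -2\le u_0\le-\eps\}. \]

\begin{Definition}
A function $U$ is \textbf{$\eps$-cylindrical at scale $\rho$} if $|U^\rho-u_0|\le\eps$ on $G_\eps$. A pair $(X,\bar u)$, consisting of a closed subset of spacetime and a function, is \textbf{$\eps$-cylindrical at scale $\rho$} if:
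\begin{itemize}
\item $\bar u$ is $\eps$-cylindrical at scale $\rho$, and on $\rho G_\eps$ it is a smooth arrival time without critical points;
\item its graph over $\rho G_\eps$ lies in $X$ and contains every $(p,t)\in X$ with $|p|\le\rho$ and $-\rho^2\le t<-2\eps\rho^2$.
\end{itemize}
\end{Definition}

The linearization of \eqref{eq_AT} at $u_0$ is $\tr_{Du_0^\perp}D^2w=0$. In the coordinates $x$, $y/|y|$ and $t=u_0(p)$, this is the heat equation on the shrinking cylinder:
\begin{equation}\label{eq_heat}
\partial_tw=\Delta_xw+\frac1{2m|t|}\Delta_{S^m}w .
\end{equation}
Let $\sV$ be the span of the solutions
\[ 1,\quad x_i,\quad y_\nu,\quad x_iy_\nu,\quad x_ix_j+2\delta_{ij}u_0, \]
with a fixed norm $\Vert\cdot\Vert$. These are polynomials in $p$ of degree at most two, so
\begin{equation}\label{eq_nodecay}
\Vert V\Vert\le C\Vert V^s\Vert\qquad\text{for }V\in\sV,\ s\le1 .
\end{equation}

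Let $\Sigma=\{|x|\le1,\ u_0=-1\}$. Fix a smooth, radial, radially non-increasing function $\phi(x)\ge0$ with $\phi(0)>0$ and support in $\{|x|<1\}$. The \textbf{moments} of a function are its integrals over $\Sigma$ against
\[ \phi,\quad\partial_i\phi,\quad y_\nu\phi,\quad y_\nu\partial_i\phi,\quad\partial_i\partial_j\phi\qquad(i\le j). \]
There are $\dim\sV$ moments, and integration by parts shows that they determine an element of $\sV$. So for a continuous function $W$ on $\rho\Sigma$ there is a unique $P_\rho W\in\sV$ such that all moments of $(W-P_\rho W)^\rho$ vanish.

\begin{Proposition}\label{Prop_decay}
For every $\La$ there are $\eps,\gamma,C_1>0$ with the following property. Let $u$ be a $\La$-model, let $X$ be a weak flow for $t>-1$, and let $0<\rho_0\le1$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $u$ and $(X,\bar u)$ are $\eps$-cylindrical at all scales in $[\rho_0,1]$;
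\item $P_{\rho_0}(u-\bar u)=0$;
\item $|u-t|\le a\jp p^4$ on $X\cap\{t=-1\}$.
\end{enumerate}
Then for all $\rho\in[\rho_0,1]$,
\[ |u-t|\le C_1a\rho^{2+\gamma}\jp{p/\rho}^4\quad\text{on }X\cap\{|t|\le\rho^2\}. \]
\end{Proposition}

\begin{Corollary}\label{Cor_unique}
For every $\La$ there is an $\eps'>0$ with the following property. If two entire $\La$-models $u,\bar u$ are $\eps'$-cylindrical at all scales $\rho\ge\rho_0$, and $P_{\rho_0}(u-\bar u)=0$, then $u=\bar u$.
\end{Corollary}

\subsection{Proof of Proposition~\ref{Prop_decay} and Corollary~\ref{Cor_unique}}

\begin{Lemma}\label{Lem_linear}
Suppose that $w$ solves \eqref{eq_heat} on $\{-1<u_0<0\}$ and $|w|\le\jp p^4$. Then there is a $V\in\sV$ such that $|(w-V)^s|\le Cs^{1/m}\jp p^4$ on $\{u_0=-1\}$ for all $s\le\frac12$.
\end{Lemma}

\begin{proof}
Write $w=w_0(x,t)+y\cdot w_1(x,t)+w_2$, where $w_2$ contains the spherical harmonics of degree at least two. Since $w$ has polynomial growth, it is obtained from its values at $t=-\frac12$ by the product of the Euclidean and spherical heat kernels. Let $t\ge-\frac14$. The eigenvalues of $-\Delta_{S^m}$ that occur in $w_2$ are at least $2(m+1)$, so $|w_2|\le C|t|^{1+1/m}\jp x^4$.

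The functions $w_0,w_1$ solve the heat equation on $\IR^k$. So their derivatives are bounded on $\{|x|\le1\}$, up to $t=0$. Their Taylor polynomials at $(0,0)$, of parabolic degree two and one respectively, are caloric and combine to an element $V\in\sV$ with $\Vert V\Vert\le C$. We get $|w-V|\le C|p|^{2+1/m}$ for $|x|\le1$ and $|w-V|\le C|p|^4$ for $|x|\ge1$. Now rescale.
\end{proof}

Put
\[ E(\rho)=\sup_{X^\rho\cap\{t=-1\}}\frac{|u^\rho-t|}{\jp p^4},\qquad\pi(\rho)=\big\Vert P_1\big((u-\bar u)^\rho\big)\big\Vert . \]

\begin{Lemma}\label{Lem_step}
There are $\kappa,\theta,\eps\in(0,\frac14)$, depending on $\La$, with the following property. Suppose that $u$ is a $\La$-model, $X$ is a weak flow for $t>-1$, and $u$ and $(X,\bar u)$ are $\eps$-cylindrical at scale $1$. Then
\[ \pi(\theta^2)\le\kappa E(\theta)\qquad\Longrightarrow\qquad\pi(\theta)+E(\theta)\le\kappa E(1). \]
\end{Lemma}

\begin{proof}
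We fix $\kappa$ and $\theta$ below; the constants $C$ do not depend on them. Suppose that there are counterexamples $u_j,X_j,\bar u_j$ with $\eps_j\to0$, and let $a_j=E_j(1)$. By Proposition~\ref{Prop_comp},
\begin{equation}\label{eq_aj}
|u_j-t|\le C_0a_j\jp p^4\quad\text{on }X_j\cap\{|t|\le1\}.
\end{equation}
In particular $a_j>0$, since otherwise the conclusion would hold. By the Hessian bound and Lemma~\ref{Lem_smooth}, both $u_j$ and $\bar u_j$ converge locally smoothly to $u_0$ on $\{-2<u_0<0\}$. Write their level sets as radial graphs $|y|=r_j$ and $|y|=\bar r_j$. On the second graph,
\[ u_j-\bar u_j=(1+o(1))\sqrt{2|t|/m}\;(r_j-\bar r_j). \]
The difference $r_j-\bar r_j$ solves a linear parabolic equation whose coefficients converge smoothly to those of the linearization at the cylinder. By \eqref{eq_aj} and interior estimates, a subsequence of $(u_j-\bar u_j)/a_j$ converges locally uniformly on $\{-1<u_0<0\}$ to a solution $w$ of \eqref{eq_heat} with $|w|\le C_0\jp p^4$.

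Let $V$ be the approximation of $w$ given by Lemma~\ref{Lem_linear}. Then
\begin{align*}
\big|\lim\pi_j(s)/a_j-\Vert V^s\Vert\big|&\le C\theta^{1/m}\qquad\text{for }s=\theta,\theta^2,\\
\limsup E_j(\theta)/a_j&\le C\Vert V^\theta\Vert+C\theta^{1/m}.
\end{align*}
To see the second bound, consider the points of $X_j$ at time $-\theta^2$. Those with $|p|\le1$ lie on the graph of $\bar u_j$, where we have uniform convergence. By \eqref{eq_aj}, those with $|p|\ge1$ contribute at most $4C_0\theta^2$.

Now \eqref{eq_nodecay} and the assumption $\pi_j(\theta^2)\le\kappa E_j(\theta)$ give
\[ \Vert V^\theta\Vert\le C\Vert V^{\theta^2}\Vert\le C\kappa\Vert V^\theta\Vert+C\theta^{1/m}. \]
Fix $\kappa$ with $C\kappa\le\frac12$. Then $\Vert V^\theta\Vert\le C\theta^{1/m}$, and so $\pi_j(\theta)+E_j(\theta)\le C\theta^{1/m}a_j$ for large $j$. This is a contradiction if $C\theta^{1/m}<\kappa$.
\end{proof}

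\begin{proof}[Proof of Proposition~\ref{Prop_decay}]
Let $\rho_i=\theta^{-i}\rho_0$. We have $\pi(\rho_0)=0$. Applying Lemma~\ref{Lem_step} successively at the scales $\rho_2,\rho_3,\dots$ gives $\pi(\rho_i)+E(\rho_i)\le\kappa E(\rho_{i+1})$ whenever $i\ge1$ and $\rho_{i+1}\le1$. Proposition~\ref{Prop_comp} gives $E(\rho')\le C_0\theta^{-2}E(\rho)$ for $\theta\rho\le\rho'\le\rho\le1$. So if $\theta^\gamma=\kappa$, then $E(\rho)\le Ca\rho^\gamma$ for all $\rho\in[\rho_0,1]$. Finally, apply Proposition~\ref{Prop_comp} at scale $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_unique}]
Let $X$ be the graph of $\bar u$, and let $\la\ge\rho_0$. If $\eps'$ is small, then the Hessian bound makes $\bar u^\la$ as close to $u_0$ as we wish in $C^1(\{|x|\le\eps^{-1},\ u_0\ge-2\})$. So $(X,\bar u)$ is $\eps$-cylindrical at all these scales. The Hessian bound also gives $|u^\la|\le C\jp p^2$. By Proposition~\ref{Prop_decay}, applied to $u^\la$ and $X^\la$,
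\[ |u-\bar u|\le C(\rho/\la)^\gamma\rho^2\jp{p/\rho}^4\quad\text{on }\{|\bar u|\le\rho^2\} \]
for $\rho_0\le\rho\le\la$. Let $\la\to\infty$ and then $\rho\to\infty$.
\end{proof}

\section{Matching the moments}\label{sec_shoot}

\subsection{Overview and statement of the main results}
We will start a finite-dimensional family of flows near the cylinder at time $-5$. We then look for a member that stays cylindrical down to a very small scale and has prescribed moments there. The first result describes the family at scales close to $1$.

\begin{Lemma}\label{Lem_initial}
Let $A\ge1$ and $\tau\in(0,1)$, and let $\eta>0$ be small depending on $A$ and $\tau$. Let $V\in\sV$ with $\Vert V\Vert\le A\eta$, and let $\Omega$ be a closed set that agrees with $\{u_0+V\ge-5\}$ in $\{|x|\le\eta^{-1/4}\}$. Suppose that $U\in C^0(\Omega)$ is an arrival time in the interior of $\Omega$, and that
\[ |U-u_0-V|\le A\eta^{4/3}\jp p^4\quad\text{on }\partial\Omega\cup\{U=-6\}. \]
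Then
\[ |U-u_0-V|\le C(A,\tau)\eta^{4/3}\jp p^4\quad\text{on }\{-6\le U\le-\tau/2\}, \]
and this set contains $\{|x|\le\eta^{-1/4},\ -3\le u_0\le-\tau\}$.
\end{Lemma}

For the second result, fix $\La$ and $A$, and let $\eps$ and $\gamma$ be as in Proposition~\ref{Prop_decay}. Fix linearly independent $V_1,\dots,V_d\in\sV$, and write $V_z=\sum z_iV_i$ for $z\in\IR^d$.

\begin{Proposition}\label{Prop_shoot}
There is a $\tau>0$, depending on these data, such that the following holds for all $\eta,\rho_0\in(0,\tau]$. Let $B=I_1\times\dots\times I_d$, where each $I_i$ is $[-\eta,\eta]$ or $[0,\eta]$. Let $F(p)$ and $U_z(p)$ be continuous in $z\in B$ and $p\in G_\tau\cup\bigcup_{\rho\in[\rho_0,1]}\rho G_\eps$. Call $(z,\rho)$ \textbf{good} if $P_\rho(U_z-F)=0$ and $U_z$ is $\eps$-cylindrical at all scales in $[\rho,1]$. Suppose that for all $z\in B$ and $\rho\in[\rho_0,1]$:
\begin{enumerate}[label=(\arabic*)]
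\item $F$ is $\eps/2$-cylindrical at scale $\rho$.
\item $|U_z-F-V_z|\le\tau\eta$ on $G_\tau$.
\item $P_\rho(U_z-F)=V_{\Phi(z,\rho)}$ for some $\Phi(z,\rho)\in\IR^d$. If $I_i=[0,\eta]$ and $z_i=0$, then $\Phi_i(z,\rho)<0$.
\item If $(z,\rho)$ is good, then the hypotheses of Proposition~\ref{Prop_decay} hold for some $X$, with $\{u,\bar u\}=\{U_z,F\}$, $a=A\eta$ and smallest scale $\rho$.
\end{enumerate}
Then $(z,\rho_0)$ is good for some $z$ in the interior of $B$.
\end{Proposition}

\subsection{Proof of Lemma~\ref{Lem_initial}}
Constants depend on $A$ and $\tau$, but not on the large number $M$ below. On the graph of $U$, for $-6\le t\le-\tau/2$, consider
\[ \varphi=\pm(u_0+V-t)-\psi,\qquad\psi=ae^{M(t+6)}\jp p^4 . \]
We claim that $\varphi<0$ for $a=2A\eta^{4/3}$. Otherwise, increase $a$ until $\max\varphi=0$. The maximum is not attained on $\partial\Omega\cup\{U=-6\}$, so \eqref{eq_W} applies and gives
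\[ M\psi\le\big|1+\tr_SD^2(u_0+V)\big|+C\psi . \]
For large $M$ this is a contradiction, once we bound the first term on the right by $C\psi$.

That bound is clear if $\psi\ge\tau/8$. Otherwise $\jp p\le\eta^{-1/3}$, so $|V|\le C\eta^{1/3}\le\tau/8$, and $\varphi=0$ implies $u_0\le-\tau/4$. Hence $|Du_0|\ge c$, while $|DV|+|D^2V|+|D\psi|\le C\sqrt\psi$. So $S$ makes an angle of at most $C\sqrt\psi$ with $Du_0^\perp$. Since $Du_0$ is an eigenvector of $D^2u_0$, we get $|1+\tr_SD^2u_0|\le C\psi$. Since $\tr_{Du_0^\perp}D^2V=0$, we get $|\tr_SD^2V|\le C\psi$. This proves the estimate.

For the last assertion, fix $x$ with $|x|\le\eta^{-1/4}$. Move radially inward from $\partial\Omega$ to $\{u_0=-\tau\}$. We have $|U-u_0|\le C\eta^{1/3}$ at the start, and for as long as $U\in[-6,-\tau/2]$. So $U$ never leaves this interval. \qed

\subsection{Proof of Proposition~\ref{Prop_shoot}}
Let $(z,\rho)$ be good and $s\in[\rho,\frac12]$. The graph of $\bar u$ over $sG_\eps$ lies in $X\cap\{|t|\le4s^2\}$. So Proposition~\ref{Prop_decay} at scale $2s$ gives
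\begin{equation}\label{eq_good}
|U_z-F|\le A'\eta s^{2+\gamma}\quad\text{on }sG_\eps,
\end{equation}
where $A'=A'(\La,A)$. By \eqref{eq_nodecay}, we have $\sup_{sG_\eps}|V_z|\ge cs^2|z|$. We can therefore fix $s_0\le\frac12$, independent of $\eta$, such that
\begin{equation}\label{eq_s0}
|V_z|\le2A'\eta s_0^{2+\gamma}\ \text{ on }s_0G_\eps\qquad\Longrightarrow\qquad|z|\le\eta/2 .
\end{equation}
Now take $\tau\le\min\{\eps s_0^2,A's_0^{2+\gamma}\}$, so that $sG_\eps\subset G_\tau$ for $s\in[s_0,1]$. If $\tau$ is small enough, then $A'\eta<\eps/2$, and (2) implies for all $z\in B$ that
\begin{equation}\label{eq_start}
|U_z-F|<\eps s_0^2/2\ \text{ on }G_\tau,\qquad|\Phi(z,s_0)-z|\le\eta/2 .
\end{equation}

Consider the relatively open set
\[ \mathcal O=\big\{(z,\rho)\in\operatorname{int}B\times[\rho_0,s_0]\ :\ |U_z^s-u_0|<\eps\text{ on }G_\eps\text{ for all }s\in[\rho,1]\big\}. \]
Every good pair with $\rho\le s_0$ lies in $\mathcal O$. Indeed, the strict inequality follows from (1), \eqref{eq_good} and \eqref{eq_start}. Moreover, $|z|\le\eta/2$ by (2), \eqref{eq_good} and \eqref{eq_s0}, and (3) excludes the faces $\{z_i=0\}$ of $B$. So the zeros of the continuous map $\Phi$ in $\mathcal O$ are exactly the good pairs in $B\times[\rho_0,s_0]$. These form a compact set, because being good is a closed condition.

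By homotopy invariance, the Brouwer degree of $\Phi(\cdot,\rho)$ over $0$ on the $\rho$-slice of $\mathcal O$ is independent of $\rho$. For $\rho=s_0$ this slice is all of $\operatorname{int}B$, by (1) and \eqref{eq_start}. By \eqref{eq_start} and (3), the component $\Phi_i(\cdot,s_0)$ is positive on the face $\{z_i=\eta\}$ and negative on the opposite face. So the degree is $1$, and there is a zero for $\rho=\rho_0$. \qed

\section{Proofs of the main results I: the classification}\label{sec_I}

Throughout this section $\MM$ is asymptotically $(n,k)$-cylindrical.

\subsection{Non-collapsing and convexity}

\begin{Proposition}\label{Prop_convex}
There is an entire $\La$-model $u$, with $\La=\La(n)$, such that $\mu_t=\mathcal H^n\lfloor\{u=t\}$ for all $t<T$. The sets $\{u\ge t\}$ have the properties in Theorem~\ref{Thm_mc}(c), and $u^\la\to u_0$ in $C^1_{\mathrm{loc}}$ as $\la\to\infty$.
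\end{Proposition}

\begin{proof}
Let $V_1,\dots,V_d$ be a basis of $\sV$, and let $B=[-\eta,\eta]^d$. Fix a cutoff function $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Fix also a smooth convex function $g$ that vanishes exactly on $(-\infty,0]$. For $z\in B$ put
\[ K_z=\big\{u_0-g(|x|-2\eta^{-1/3})+\chi(\eta^{1/3}|x|)V_z\ge-5\big\}. \]
The set $K_0$ is a convex capped cylinder. Near its boundary, the defining function has bounded derivatives and its gradient is bounded away from zero, uniformly in $\eta$. The rotational principal curvatures give $H\ge c$. The term containing $V_z$ is $O(\eta^{1/3})$ in $C^2$ there. So for small $\eta$ all $K_z$ lie in $\{u_0\ge-6\}$ and are $\alpha$-non-collapsed, with $\alpha=\alpha(n)$.

Let $U_z$ be the $\La$-models given by Lemma~\ref{Lem_model}. They depend continuously on $z$, by the comparison principle for level set flow. On $\partial K_z$ the function $u_0+V_z+5$ vanishes for $|x|\le\eta^{-1/3}$, and elsewhere its absolute value is at most $C+C\eta|p|^2\le C\eta^{4/3}\jp p^4$. So for each $\tau$ and small $\eta$, Lemma~\ref{Lem_initial} gives
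\begin{equation}\label{eq_Uz}
|U_z-u_0-V_z|\le C(\tau)\eta^{4/3}\jp p^4\quad\text{on }\{|x|\le\eta^{-1/4},\ -2\le u_0\le-\tau\}.
\end{equation}
Here the truncation $h$ has no effect, since the arrival time exceeds $-3$ on this set.

After a time shift we may assume that $T>0$. Let $X=\spt\MM\cap\{t\le T'\}$, for any $T'\in(0,T)$. Let $\bar u(p)$ be the time in $[2u_0(p),\frac12u_0(p)]$ at which $\MM$ passes through $p$, wherever there is exactly one such time. By Definition~\ref{Def_ac}, $\bar u^\la\to u_0$ locally smoothly on $\{y\ne0\}$, and $(X,\bar u)$ is $\eps/2$-cylindrical at all scales $\rho\ge\rho_*$, for some $\rho_*$.

We apply Proposition~\ref{Prop_shoot} with $F=\bar u^\la$ and $\rho_0=\rho_*/\la$, where $\eta$ is small and fixed, and $\la$ is large. Conditions (1) and (3) are clear, and (2) follows from \eqref{eq_Uz}. For (4) we use the model $U_z$ and the pair $(X^\la,F)$. We have to show that
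\[ |U_z+1|\le A\eta\jp p^4\quad\text{on }X^\la\cap\{t=-1\}, \]
with $A=A(n)$. If $|p|\le\eta^{-1/4}$, then $|u_0+1|\le\eta$ for large $\la$, and we use \eqref{eq_Uz} with $\tau=\frac12$. If $|p|\ge\eta^{-1/4}$, we use $|U_z+1|\le3$.

So for every large $\la$ there is a good pair $(z,\rho_*/\la)$. This property does not involve $T'$. The function $u_\la=U_z^{1/\la}$ is $\eps$-cylindrical at scale $\rho_*$, and by Proposition~\ref{Prop_decay},
\[ |u_\la-t|\le C(\rho/\la)^\gamma\rho^2\jp{p/\rho}^4\quad\text{on }\spt\MM\cap\{|t|\le\rho^2\} \]
for $\rho_*\le\rho\le\la$. By the Hessian bound, a subsequence of $u_\la$ converges in $C^1_{\mathrm{loc}}$ to an entire $\La$-model $u$, and $\spt\MM\subset\{u=t\}$. Theorem~\ref{Thm_mc}(c) applies to the sets $\{u\ge t\}$. Since $u$ extends $\bar u$, the Hessian bound also gives $u^\la\to u_0$ in $C^1_{\mathrm{loc}}$.

For $t<\sup u$ the hypersurface $\{u=t\}$ is smooth and connected. By the constancy theorem for integral varifolds, $\mu_t$ is an integer multiple of its area measure for almost every such $t$. By Brakke's inequality the multiplicity is non-increasing. It equals $1$ for $t\ll0$, and unit-regularity prevents it from dropping to $0$. Brakke's inequality now gives $\mu_t=\mathcal H^n\lfloor\{u=t\}$ at the remaining times; both sides vanish for $t\ge\sup u$.
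\end{proof}

\subsection{The linear part}

\begin{Lemma}\label{Lem_Liouville}
Let $e\in\IR^{n+1}$. If $W=u(\cdot+e)-u$ is non-negative on some set $\{u\le t_0\}$, then $W$ is constant.
\end{Lemma}

\begin{proof}
We apply Proposition~\ref{Prop_comp} at large scales to the graph of $u$ and to the models $u(\cdot+e)+\mathrm{const}$. The case $a=0$ shows that $W\ge0$ everywhere. Subtract a constant so that $\inf W=0$. Fix $L=10nC_0$ and a point $p_0$, and for large $\rho$ put
\[ \Gamma_\rho=\{u=-\rho^2,\ |p|\le L\rho\},\qquad\omega_\rho=\min_{\Gamma_\rho}W,\qquad J(\rho)=\sup_{\{u=-\rho^2\}}W\jp{p/\rho}^{-4}. \]
On $\{u=-\rho^2\}$ we have $\omega_\rho-W\le\omega_\rho L^{-4}\jp{p/\rho}^4$. Hence $\omega_\rho-W(p_0)\le4C_0L^{-4}\omega_\rho$, and so $\omega_\rho\le2W(p_0)$.

At large scales both flows are smoothly close to the cylinder. There, as in the proof of Lemma~\ref{Lem_step}, $W^\rho$ is comparable to the difference of the rescaled radius functions. This difference is a non-negative solution of a uniformly parabolic linear equation with bounded coefficients. The parabolic Harnack inequality gives
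\[ \max_{\Gamma_\rho}W\le C\omega_{\rho/2}\le CW(p_0), \]
where $C$ does not depend on $p_0$. For $|p|\ge L\rho$ we use Proposition~\ref{Prop_comp} at scale $L\rho$. Together, these bounds give
\[ J(\rho)\le CW(p_0)+4C_0L^{-4}J(L\rho)\le CW(p_0)+L^{-3}J(L\rho). \]
The Hessian bound gives $J(\rho)=O(\rho)$, so iteration yields $J(\rho)\le CW(p_0)$ for all large $\rho$. Apply Proposition~\ref{Prop_comp} once more and let $\rho\to\infty$ to obtain $\sup W\le CW(p_0)$. Since $p_0$ is arbitrary, $W=0$.
\end{proof}

Let $N$ be the space of vectors $e$ for which $\partial_eu$ is constant. Since $u^\la\to u_0$, we have $N\subset\IR^k$. After a rotation of $\IR^k$, it is the space of the variables $x''$, and
\[ u=b\cdot x''+f(x',y). \]
The superlevel sets of $f$ are compact. Otherwise some convex set $\{u\ge t_0\}$ would have a recession direction $e\ne0$ with $e\perp N$. This would be a recession direction of $\{u\ge t\}$ for all $t\le t_0$. So Lemma~\ref{Lem_Liouville} would apply to all positive multiples of $e$, and would give $e\in N$. After a time shift we may therefore assume that $\max f=0$.

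If $b\neq0$, then $H=1/|Du|\le1/|b|$. If $b=0$, then $\{f=t\}$ is a compact, convex ancient flow, and $\max H$ is non-decreasing by Hamilton's Harnack inequality \cite{Ham}. This completes the proof of Theorem~\ref{Thm_precise}(a).

\subsection{Symmetries}
Let $\eps'$ be as in Corollary~\ref{Cor_unique}.

\begin{Lemma}
After a translation, $u$ is radial in $y$.
\end{Lemma}

\begin{proof}
Consider the rigid motions $\Psi$ obtained by exponentiating the Killing fields $(-O^Ty,\ Ox+v)$, where $v\in\IR^{m+1}$ and $O$ is an $(m+1)\times k$ matrix. The derivative of $u_0$ along such a field is $-y\cdot(Ox+v)/m$. So the moments of $u_0\circ\Psi$ against $y_\nu\phi$ and $y_\nu\partial_i\phi$, as functions of $(O,v)$, define a local diffeomorphism that fixes $0$.

Since $u^\la\to u_0$ in $C^1_{\mathrm{loc}}$, there are $\Psi_\la\to\operatorname{id}$ for which these moments of $\tilde u=u^\la\circ\Psi_\la$ vanish. For large $\la$, the function $\tilde u$ is $\eps'$-cylindrical at all scales $\rho\ge1$. Composing it with an element of $O(m+1)$ changes none of its moments. So $\tilde u$ is $O(m+1)$-invariant by Corollary~\ref{Cor_unique}. The axis of its blow-down is then an invariant $k$-plane close to $\IR^k$, so it is $\IR^k$. Hence the linear part of $\Psi_\la$ preserves $\IR^k$, and $u$ is rotationally symmetric about an axis parallel to $\IR^k$.
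\end{proof}

To find the reflection symmetries we have to move the center along $\IR^l$. The next lemma will show that the flow is still cylindrical about the new center.

\begin{Lemma}\label{Lem_bounds}
The function $u-u_0$ is non-decreasing in $|y|$. Moreover, $f\le(1-o(1))u_0$ as $|y|\to\infty$, uniformly in $x'$.
\end{Lemma}

\begin{proof}
Let $r=|y|$. At a regular point, the level set has $m$ principal curvatures equal to $-\partial_ru/(r|Du|)$, and the others are non-negative. Since $H=1/|Du|$, we get $\partial_ru\ge-r/m=\partial_ru_0$. This inequality is trivial at critical points.

Suppose that the second assertion fails. Then there are $\beta\in(0,\frac12)$, $\rho_j\to\infty$ and $\xi_j\in\IR^l$ such that $\{u\ge-\rho_j^2\}$ contains the disk
\[ \{x=\xi_j,\ |y|\le(1+4\beta)\sqrt{2m}\,\rho_j\}. \]
For any $L$ and large $j$, it also contains $\{|x|\le2L\rho_j,\ |y|\le(1-2\beta)\sqrt{2m}\,\rho_j\}$. By convexity, $\hat u=u(\frac12\xi_j+\cdot)^{\rho_j}$ is at least $-1$ on $\{|x|\le L,\ u_0\ge-1-\beta\}$. So every point of $\{\hat u=-1\}$ has $|x|\ge L$ or $u_0\le-1-\beta$. Thus $u_0+\beta-t\le2L^{-4}\jp p^4$ on the graph of $\hat u$ at time $-1$.

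We have $-1\le\hat u(0)\le0$, because $\max f=0$. Proposition~\ref{Prop_comp}, applied to the model $u_0+\beta$ and evaluated at $(0,\hat u(0))$, gives $\beta\le2C_0L^{-4}$. This is false for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_precise}(b)]
Since $f$ has compact superlevel sets, the integral $\int_\Sigma u(\xi+\rho p)\phi$ attains its maximum over $\xi\in\IR^l$ at some $\xi_\rho$. We claim that for large $\rho$ the function $\tilde u=u(\xi_\rho+\cdot)$ is $\eps'$-cylindrical at all scales $s\ge\rho$.

To see this, let $s_j\ge\rho_j\to\infty$ and $u_j=u(\xi_{\rho_j}+\cdot)^{s_j}$. Comparison with $\xi=0$ shows that $u\ge-(1+o(1))\rho_j^2$ at some point of $\xi_{\rho_j}+\rho_j\Sigma$. By the first part of Lemma~\ref{Lem_bounds}, we have $u_j\ge u_0-o(1)$ at some point of $\{|x|\le1,\ u_0=-3\}$. By the second part, and since $b/s_j\to0$, we have $\limsup u_j\le u_0$. So a subsequence converges to an entire model $u_\infty\le u_0$, with equality at a point of $\{u_0=-3\}$. At every such point $Du_\infty=Du_0\neq0$, so both flows are smooth there. The strong maximum principle gives equality on all of $\{u_0=-3\}$. Then Proposition~\ref{Prop_comp} with $a=0$ gives equality on $\{u_0\ge-3\}$. This proves the claim.

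By maximality, the moments of $\tilde u^\rho$ against $\partial_i\phi$ vanish for $i\le l$. After a rotation of $\IR^l$, so do those against $\partial_i\partial_j\phi$ for $i<j\le l$. For $i\le l$, consider the difference between $\tilde u^\rho$ and its reflection in $x_i$. It is odd in $x_i$, radial in $y$ and independent of $x''$. So all its moments vanish, and it is zero by Corollary~\ref{Cor_unique}. Move $\xi_\rho$ to the origin. Then $f(0)=\max f$ by symmetry and convexity.
\end{proof}

We will also need the strict inequality
\begin{equation}\label{eq_strict}
x_i\,\partial_iu<0\qquad\text{at regular points with }x_i\ne0,\quad i\le l .
\end{equation}
The weak inequality follows from symmetry and convexity. If equality held at a point, then the segment joining it to its mirror image would lie in a level set. Time-slices of a smooth flow are real analytic, so the whole line would lie in that level set. This is impossible, because the level sets of $f$ are compact.

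\subsection{Identification of the models}

\begin{proof}[Proof of Theorem~\ref{Thm_precise}(c)]
We apply Proposition~\ref{Prop_shoot} again. This time the fixed flow is the model, so we need no curvature estimates for the family. Choose $\rho_*$ such that $u$ is $\eps/2$-cylindrical at all scales $\rho\ge\rho_*$. Let $F=u^\la$, $\rho_0=\rho_*/\la$ and
\[ V_z=z_0-\sum_{i=1}^lz_i(x_i^2+2u_0),\qquad z\in B=[-\eta,\eta]\times[0,\eta]^l . \]
As before, $\eta$ is small and $\la$ is large depending on $\eta$. The set $\Omega_z=\{u_0+V_z\ge-5\}$ is the product of $\IR^{k-l}$ with an ellipsoid $\EE_z$, whose coefficients $a_i$ are comparable to $z_i$. Let $f_z$ solve \eqref{eq_Dir} on $\EE_z$ with $\beta=|b|/\la$. Then
\[ U_z=\la^{-1}b\cdot x''+f_z-5 \]
is an arrival time in the interior of $\Omega_z$. It depends continuously on $z$ by Subsection~\ref{subsec_Dir}.

\emph{Conditions (1) and (2).} The first is clear. On $\partial\Omega_z$ we have $|U_z-u_0-V_z|\le|b||p|/\la$. On $\{U_z=-6\}$ we have $|b||p|\ge\la$ and $|U_z-u_0-V_z|\le C\jp p^2$. So Lemma~\ref{Lem_initial} applies for large $\la$, and it implies (2).

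\emph{Condition (3).} The difference $U_z-F$ is independent of $x''$, even in $x_1,\dots,x_l$ and radial in $y$. So at every scale its moments vanish, except possibly those against $\phi$ and $\partial_i^2\phi$ for $i\le l$. Hence $P_\rho(U_z-F)$ has the form $V_\Phi$. If $z_i=0$ for some $i\ge1$, then $U_z$ is independent of $x_i$, and \eqref{eq_strict} gives
\[ -2\Phi_i\int_\Sigma\phi=\int_\Sigma(U_z-F)^\rho\,\partial_i^2\phi=\int_\Sigma\partial_i(F^\rho)\,\partial_i\phi>0 . \]

\emph{Condition (4).} Let $X_z$ be the union of the graph of $U_z$ with the set $\{|p|^2+2nt\ge\la\}$. The second set is a union of shrinking spheres. It contains all points of the graph over $\partial\Omega_z$ with $t\ge-1$, because these have $|b||p|\ge4\la$. So $X_z$ is a weak flow for $t>-1$. Since $U_z$ is non-increasing in $|y|$, the pair $(X_z,U_z)$ is $\eps$-cylindrical at a scale $\rho\le1$ whenever $U_z$ is.

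On $X_z\cap\{t=-1\}$ we have $|u_0+1|\le C(n)\eta\jp p^4$. On the graph this follows from Lemma~\ref{Lem_initial} with $\tau=\frac12$, and on the second set it holds for large $\la$. For large $\la$ we also have $|F-u_0|\le\eta\jp p^4$ everywhere, by local convergence and the Hessian bound. So (4) holds for the model $F$ and the pair $(X_z,U_z)$.

We obtain a good pair $(z,\rho_*/\la)$ with $z_1,\dots,z_l>0$. Put $u_\la=U_z^{1/\la}$. By Proposition~\ref{Prop_decay},
\[ |u-u_\la|\le C(\rho/\la)^\gamma\rho^2\jp{p/\rho}^4\quad\text{on }\{|u_\la|\le\rho^2\} \]
for $\rho_*\le\rho\le\la$. The domains of the $u_\la$ exhaust $\IR^{n+1}$, and $|u_\la|\le3\rho_*^2$ on $\rho_*G_\eps$. Given a ball containing $\rho_*G_\eps$, choose $\rho\ge2\rho_*$ such that $|u|+1<\rho^2$ on it. By connectedness, for large $\la$ the estimate holds on the whole ball. So $u_\la\to u$ locally uniformly.

Up to a constant, $u_\la-b\cdot x''$ solves \eqref{eq_Dir} on $\la\EE_z$ with $\beta=|b|$. Since $\eta$ can be arbitrarily small, a diagonal sequence has $a_i\to0$.
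\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
If $l=0$, then $f$ is radial. We obtain (A) if $b=0$ and (C) if $b\neq0$. If $l\ge1$, then Theorem~\ref{Thm_precise}(c) gives (B) if $b=0$ and (D) if $b\ne0$. In the last case $k\ge l+1\ge2$.
\end{proof}

\section{Proofs of the main results II: mean convex neighborhoods}\label{sec_II}

This section follows the argument of \cite{CHHW} and \cite[Section~7]{BL2}. It uses two further known results. Cylinders are isolated among shrinkers \cite{CIM}. An ancient flow that is sufficiently close to some $(n,k)$-cylinder at every large scale is, after a rotation, asymptotically $(n,k)$-cylindrical \cite{CM15}; see also \cite{BL1} for this formulation. By a \emph{neck} we mean closeness to a cylinder within a fixed tolerance that is small enough for the second result.

\begin{proof}[Proof of Corollary~\ref{Cor_MCN}]
Let $\mathbf x_j\to\mathbf x_0=(p_0,t_0)$ and $s_j\to0$. We claim that every limit of $s_j^{-1}(\MM-\mathbf x_j)$ is empty, a multiplicity one plane, or a rotation of an asymptotically $(n,k')$-cylindrical flow with $k'\le k$.

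Choose $k'$ minimal such that, for a subsequence and some scales $r_j$ with $r_j/s_j\to\infty$, the flows $r_j^{-1}(\MM-\mathbf x_j)$ converge to a rotated $(n,k')$-cylinder. By assumption $k'\le k$. Let $r_j'\ge s_j$ be minimal such that there is an $(n,k')$-neck about $\mathbf x_j$ at all scales in $(r_j',r_j]$. Then a subsequential limit $\MM'$ of $(r_j')^{-1}(\MM-\mathbf x_j)$ is asymptotically cylindrical. This proves the claim unless $r_j'/s_j\to\infty$.

In that case $\MM'$ is not singular at the origin. Otherwise it would be of type (A) or (B), with the origin in its extinction set. Type (A) contradicts the minimality of $r_j'$. Type (B) contradicts the minimality of $k'$, because its compact factor becomes extinct in a round point \cite{Hui}. So the limit at the smaller scale $s_j$ is a plane or empty, and the claim is proved.

Suppose that $\mathbf x_j\to\mathbf x_0$ are singular points. Any limit of tangent flows at $\mathbf x_j$ is a limit as in the claim. It is self-similar and singular at the origin, so it is an $(n,k')$-cylinder with $k'\le k$. Since cylinders are isolated, the tangent flows at $\mathbf x_j$ are such cylinders for large $j$.

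If the $\mathbf x_j$ are regular points, let $s_j$ be their regularity scales. The limit is regular at the origin and is not a plane. So its mean curvature is non-zero, and $H(\mathbf x_j)\ne0$ for large $j$.

Next, suppose that distinct points $\mathbf x_j=(p_j,t_j)$ and $(p_j,t_j')$ of $\spt\MM$ converge to $\mathbf x_0$. Let $s_j$ be the larger of $|t_j-t_j'|^{1/2}$ and the regularity scale at $\mathbf x_j$. The limit is not a plane, so by Theorem~\ref{Thm_precise} it passes through each point only once. Hence $|t_j-t_j'|=o(s_j^2)$, and the convergence is smooth near the origin. This is impossible, because the limit has non-zero speed.

So in a compact neighborhood of $\mathbf x_0$, the support is the graph of a continuous function on a compact set $\Omega\ni p_0$. Suppose that $q_j\to p_0$ with $q_j\notin\Omega$. Let $p_j\in\Omega$ be a nearest point to $q_j$, let $\mathbf x_j$ be the point of the graph over it, and let $s_j=|p_j-q_j|$. The limit contains the origin and never enters a certain ball. By Theorem~\ref{Thm_precise}, it must be a plane. So $\mathbf x_j$ is regular for large $j$. Since $H(\mathbf x_j)\ne0$, the point $p_j$ is interior to $\Omega$, which contradicts its choice. Thus $\Omega$ is a neighborhood of $p_0$.
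\end{proof}

\end{document}
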